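\documentclass[10pt,fleqn]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{cite}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\dy}{\partial}
\newcommand{\gb}{\nabla}
\newcommand{\Real}{\mathbb{R}}
\newcommand{\Zahl}{\mathbb{Z}}
\newcommand{\ex}{\mathrm{e}}
\newcommand{\im}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tht}{\theta}
\newcommand{\vtt}{\vartheta}
\newcommand{\EV}{{\sf E}}
\newcommand{\Proj}{{\sf P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\av}[1]{\langle#1\rangle}
\newcommand{\Av}[1]{\Bigl\langle#1\Bigr\rangle}
\newcommand{\pr}[1]{[\![#1]\!]}
\newcommand{\lpp}{\lessapprox}

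\begin{document}

\title[Inertial--convective tracer spectrum]
{Tracer turbulence in the inertial--convective range: the $k^{-4/3}$ spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A passive tracer with diffusivity $\kappa$ is stirred by a Gaussian incompressible velocity with energy spectrum $|k|^{-1-2\alpha}$, whose modes decorrelate on their turnover times.
The Obukhov--Corrsin theory predicts the tracer spectrum $|k|^{\alpha-2}$.
In dimensions $d\ge3$ and for $1/(d+2)<\alpha<1/2$, we prove that the mean spectrum is instead asymptotic to a multiple of $|k|^{2\alpha-2}$ throughout the range $1\ll|k|\ll\kappa^{-1/(1+2\alpha)}$.
The coefficient is an explicit constant times the dissipation weighted by the local speed, and it stays away from $0$ and $\infty$ as $\kappa\to0$.
A three-dimensional Kolmogorov velocity thus gives $|k|^{-4/3}$ in place of $|k|^{-5/3}$.
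\end{abstract}

\maketitle

\section{Introduction and Setup}\label{s:intro}

Let a tracer $\tht(t,x)$ be stirred by a given incompressible velocity $u(t,x)$ and supplied by a steady source $g(x)$, so that
\begin{equation}\label{q:tht}
  \dy_t\tht+u\cdot\gb\tht=\kappa\Delta\tht+g.
\end{equation}
Suppose that the energy spectrum of $u$ is proportional to $|k|^{-1-2\alpha}$, Kolmogorov's value being $\alpha=\frac13$.
Classical theory then distinguishes two ranges.
At the largest wavenumbers diffusion dominates, and Batchelor, Howells and Townsend \cite{bht} predicted a tracer spectrum equal to $|k|^{-4}$ times the energy spectrum.
At smaller wavenumbers, in the inertial--convective range, the tracer variance cascades.
There Obukhov \cite{obukhov} and Corrsin \cite{corrsin} predicted $|k|^{\alpha-2}$.

The first prediction was established for synthetic velocities with random phases by Jolly and Wirosoetisno \cite{jw}, with extensions in \cite{jw3,jwl}.
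Their idea is to expand $\tht$ in Picard iterates and to compute the mean square of the first iterate on dyadic shells, where averaging over the phases leaves only diagonal terms.
The later iterates are then shown to be smaller.
Since this is an expansion about the heat equation, it does not reach the inertial--convective range.

Spectra in that range are well understood for Kraichnan's white-in-time velocity \cite{kraichnan}, for which the two-point equation closes; see \cite{ggm,dgp,rowan}.
Without such a closure, the known results concern dissipation and regularity.
They hold for specially constructed deterministic flows \cite{av,bsw} and for static random fields with H\"older exponent near $-1$ \cite{abk}.
They also hold for a random model in which small eddies are transported by large ones \cite{jimenez}.
For that model, under restrictions on its parameters, Fefferman and Mayboroda \cite{fm} proved Richardson dispersion and anomalous dissipation, and De~Lellis \cite{delellis} proved Sobolev upper bounds for all exponents below the Obukhov--Corrsin one.
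We know of no earlier proof of an asymptotic law for the inertial--convective spectrum when the velocity has a non-zero correlation time.

In this paper we prove such a law for a sum of independent Gaussian Fourier modes, the type of velocity used in kinematic simulations \cite{fung}.
The exponent is not the classical one, because a fluid particle moving with velocity $V$ crosses an eddy of size $r$ in a time $r/|V|$, long before the eddy decays.
The eddy diffusivity is then $r^{1+2\alpha}/|V|$ in place of $r^{1+\alpha}$.
This heuristic is due to Thomson and Devenish \cite{td}, and its consequences for pair dispersion have been debated since \cite{eb,nn}.
Colombo, Hess-Childs and Rowan \cite{chr} recently used sweeping and a finite-range decomposition to identify $\alpha=\frac12$ as the threshold for uniqueness of trajectories in static random fields.

As in \cite{jw}, we use a first iterate, but we iterate about uniform motion with the local velocity, one scale at a time and on the side of the test function.
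Averaging over the modes again leaves only diagonal terms, which sum to the eddy diffusivity.
The remainders must be small \emph{relative to the unknown spectrum}, uniformly in $\kappa$, and this is the main work.
Corrections of this kind are classical in weak-coupling limits \cite{kp}, and test functions adapted to the eddy diffusivity through a radial equation appear in \cite{dgp,delellis}.
Our result concerns the ensemble and time mean of the spectrum.
It does not cover two dimensions or static velocities, and it makes no claim about Navier--Stokes turbulence.

\medskip\hbox to\hsize{\qquad\hrulefill\qquad}\medskip

We work on the periodic box $[0,2\pi]^d$ with $d\ge3$, and put
\[
  n=d-1,\qquad \xi=1+2\alpha,\qquad p=1-2\alpha,\qquad 0<\alpha<\tfrac12 .
\]
With $P_k=I-k\otimes k/|k|^2$, the velocity is the real centred Gaussian field
\begin{equation}\label{q:u}
  u=\sum_{k\ne0}u_k(t)\ex^{\im k\cdot x},\qquad
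  \EV\,u_k(t)\otimes\overline{u_j(s)}=\delta_{jk}|k|^{-d-2\alpha}P_k\,\Phi\bigl(|k|^{1-\alpha}(t-s)\bigr).
\end{equation}
Its modes have independent uniform phases, apart from $u_{-k}=\overline{u_k}$, and $|k|^{\alpha-1}$ is the turnover time.
We take correlation functions of the form
\begin{equation}\label{q:Phi}
  \Phi(t)=\int_0^\infty s^{d+2\alpha+1}\hat\varphi(s)^2\varrho(t/s^{1-\alpha})\dd s,\qquad\Phi(0)=1.
\end{equation}
Here $\varphi$ is any smooth real radial function supported in $|x|\le\frac12$, suitably normalised, and $\varrho\in C_c^\infty(-1,1)$ is any even positive definite function with $\varrho(0)=1$.

The covariance of $u_k$ equals $|k|^2P_k\int_0^\infty s^{d+2\alpha+1}\hat\varphi(s|k|)^2\varrho(t/s^{1-\alpha})\dd s$.
Splitting this integral into $s>1$ and the intervals $(\ell/2,\ell]$, we can realise $u$ as a sum of independent smooth divergence-free Gaussian fields,
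\[
  u=u_*+\sum_{\ell=1,\frac12,\frac14,\dots}u_\ell .
\]
From now on a subscript on $u$ denotes a scale.
By Poisson summation, the covariance of the \emph{piece} $u_\ell$ is the periodisation of
\begin{equation}\label{q:Cl}
  C_\ell(t,x)=\ell^{2\alpha}C_1(t/\ell^{1-\alpha},x/\ell).
\end{equation}
The matrix $C_1$ is smooth, symmetric, divergence-free, even in $t$ and in $x$, and supported in $|t|\le1$, $|x|\le1$.
As $|k|^2P_k=|k|^2I-k\otimes k$, we may also write $u_\ell=\operatorname{div}\psi_\ell$, where the antisymmetric Gaussian matrix $\psi_\ell$ scales in the same way with amplitude $\ell^{1+\alpha}$.

The initial tracer is deterministic and bounded, and $g$ is smooth and not constant.
Since $u$ is H\"older continuous, $\tht$ is a classical solution for $t>0$.
Fix $t_*>0$, and let $\av{\cdot}$ denote the average over $x$, over $t\in(0,t_*)$ and over the velocity.
We write
\[
  \chi=2\kappa|\gb\tht|^2,\qquad W(y)=W(t,x,y)=|\tht(t,x+y)-\tht(t,x)|^2 .
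\]
By the maximum principle and the energy identity, $\sup|\tht|$ and the space--time mean of $\chi$ are bounded independently of $\kappa$ and of the realisation of $u$.
We fix a time weight $0\le\vtt\in C_c^\infty(0,t_*)$, not identically zero.
The projection onto $K\le|k|<2K$ is $\Proj_{K,2K}$, and $\simeq$ means that the ratio of the two sides tends to $1$.
The constants $c$, $C$ and those implied by $\lesssim$ never depend on $\kappa$ or on the scale under study.

\section{Tracer Spectrum}\label{s:spec}

The spectrum is governed by the dissipation weighted by the local speed,
\[
  \cX=\av{\vtt\,\chi\,|u|}.
\]

\begin{theorem}\label{t:main}
Let $d\ge3$ and $1/(d+2)<\alpha<\frac12$.
Let $u$ be given by \eqref{q:u}--\eqref{q:Phi}, and let $\tht$ solve \eqref{q:tht}.
Then, as $K\to\infty$ and $\kappa K^{1+2\alpha}\to0$,
\begin{equation}\label{q:main}
  \av{\vtt\,|\Proj_{K,2K}\tht|^2}\simeq A\,(1-2^{-p})\,\cX\,K^{-p},
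\end{equation}
where
\[
  A=\frac{2^p\,\Gamma(\frac{n+p}2)}{np\,c_1\,\Gamma(\frac n2)\,\Gamma(1-\frac p2)},\qquad
  c_1=2\pi\int_{\Real^n}(1-\cos k_1)\Bigl(1-\frac{k_1^2}{|k|^2}\Bigr)\frac{\dd k}{|k|^{n+\xi}} .
\]
Moreover $0<c\le\cX\le C$ for all sufficiently small $\kappa$, and the left side of \eqref{q:main} is at most $CK^{-p}$ for all $K\ge1$ and $\kappa\in(0,1]$.
\end{theorem}

Dividing \eqref{q:main} by the width of the shell gives the spectrum $K^{2\alpha-2}$, which exceeds the Obukhov--Corrsin prediction by a factor $K^\alpha$.
For $d=3$ and $\alpha=\frac13$ it is $K^{-4/3}$ in the range $1\ll K\ll\kappa^{-3/5}$.
No smallness of $u$ is assumed, and $A$ does not depend on $\Phi$.

The theorem follows from two lemmas on the regions where $|u|$ is comparable to a given $v\in2^{\alpha\Zahl}$.
They hold for every $\alpha\in(0,\frac12)$; the lower restriction on $\alpha$ serves only to discard the nearly stagnant regions.
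Let $b(s)=\ex^{-1/(s(1-s))}$ on $(0,1)$ and $b=0$ elsewhere.
For $0<t_1<t_2<t_*$ put
\[
  h_v(t,V)=b\Bigl(\frac{t-t_1}{t_2-t_1}\Bigr)\,b\Bigl(\frac{|V|}{4v}-\frac1{16}\Bigr),
\]
so that $v/4<|V|<5v$ where $h_v>0$.
Choose also $0\le\zeta\in C_c^\infty(\frac12,2)$ such that the functions $\zeta_v(V)=\zeta(|V|/v)$ sum to $1$ for $V\ne0$.
If $(t_1,t_2)$ contains the support of $\vtt$, then $\vtt\zeta_v\lesssim h_v$.
Inside averages these weights are evaluated at $V=u(t,x)$, and we decompose $y=y_\perp+y_\parallel e$ along the direction $e=u/|u|$.

\begin{lemma}\label{t:upper}
Let $0<\beta<\alpha$.
For all sufficiently small $r$, all $\kappa\in(0,1]$, $|y|\le r$ and $r^\beta\le v\le\log(1/r)$,
\[
  \av{h_vW(y)}\le Cv\,r^p\av{h_v\chi}+Cr^{2+p}(\log1/r)^{1/\alpha}.
\]
\end{lemma}

\begin{lemma}\label{t:limit}
Fix $v$ and a continuous compactly supported function $q$ of $(|y_\perp|,y_\parallel)$, and put $a=2/(npc_1)$.
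As $r\to0$ and $\kappa r^{-\xi}\to0$,
\[
  r^{-p}\Av{\vtt\zeta_v\int W(ry)\,q\dd y}-a\,\av{\vtt\zeta_v\chi|u|}\int|y_\perp|^pq\dd y\to0 .
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{t:main}]
The bound $\cX\le C$ holds because $\EV\sup|u|<\infty$ and the space--time mean of $\chi$ is bounded.

For the lower bound, choose $(t_1,t_2)$ on which $\vtt\ge c$, so that $\cX\gtrsim\av{h_1\chi}$.
Suppose that $\av{h_1\chi}\to0$ along a sequence $\kappa\to0$.
A subsequence of the tracers converges weakly, in $L^2$ of time, space and probability, to some $\bar\tht$.
Almost surely $\dy_t\bar\tht+\operatorname{div}(u\bar\tht)=g$ in distributions.
By Lemma~\ref{t:upper} and lower semicontinuity, $\av{h_1|\bar\tht(t,x+y)-\bar\tht(t,x)|^2}=o(|y|^2)$.
Hence almost surely $\gb\bar\tht=0$ in the open set where $h_1(t,u(t,x))>0$.
In that set $\dy_t\bar\tht=g$, and therefore $\gb g=0$.
But each point $(t,x)$ with $t_1<t<t_2$ lies in the set with positive probability, and $g$ is not constant.
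This contradiction shows that $\cX\ge c$ for small $\kappa$.

Now let $(t_1,t_2)$ contain the support of $\vtt$, and choose $p/d<\beta<\alpha$; this is possible since $\alpha>1/(d+2)$.
Let $|y|\le r$ and write $\av{\vtt W(y)}=\sum_v\av{\vtt\zeta_vW(y)}$.
As $W$ is bounded and $u(t,x)$ is a non-degenerate Gaussian vector, the terms with $v<r^\beta$ contribute $O(r^{\beta d})=o(r^p)$.
Those with $v>\log(1/r)$ contribute $o(r^p)$ as well.
Lemma~\ref{t:upper} thus gives, for any set $I$ of speeds,
\begin{equation}\label{q:sumv}
  \sum_{v\in I}\av{\vtt\zeta_vW(y)}\le Cr^p\sum_{v\in I}v\av{h_v\chi}+o(r^p),
\end{equation}
uniformly in $\kappa$.
Since $\sum_vvh_v\lesssim|u|$, it follows that
\begin{equation}\label{q:Sup}
  \av{\vtt W(y)}\le C|y|^p\qquad\text{for all }y.
\end{equation}

If $I$ is the complement of $[1/M,M]$, the sum on the right of \eqref{q:sumv} is at most $C\av{\chi|u|\mathbf 1_{|u|\notin[5/M,M/4]}}$.
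This tends to $0$ as $M\to\infty$, uniformly in $\kappa$.
We may therefore sum Lemma~\ref{t:limit} over $v$.
With $r=1/K$, in the limit stated in the theorem, we obtain
\begin{equation}\label{q:Slim}
  \frac{K^p}{\cX}\int\av{\vtt W(y/K)}\,q(y)\dd y\to a\int|y_\perp|^pq(y)\dd y
\end{equation}
for continuous compactly supported radial $q$.
By \eqref{q:Sup} this extends to the Gaussian density $q$ with covariance $2sI$, for any $s>0$.

Let $\tht_k$ be the Fourier coefficients of $\tht$, and put $\mathcal N(\lambda)=\sum_{|k|^2\ge\lambda K^2}\av{\vtt|\tht_k|^2}$.
For the Gaussian $q$, the integral on the left of \eqref{q:Slim} is
\[
  2\sum_k\av{\vtt|\tht_k|^2}\bigl(1-\ex^{-s|k|^2/K^2}\bigr)=2\int_0^\infty s\,\ex^{-s\lambda}\mathcal N(\lambda)\dd\lambda .
\]
Taking $s=1$ and using \eqref{q:Sup} gives $\mathcal N(1)\le CK^{-p}$, the asserted uniform bound.
The right side of \eqref{q:Slim} is
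\[
  a\,(4s)^{p/2}\,\frac{\Gamma(\frac{n+p}2)}{\Gamma(\frac n2)}=2\int_0^\infty s\,\ex^{-s\lambda}A\lambda^{-p/2}\dd\lambda .
\]
Convergence of Laplace transforms for all $s>0$ implies convergence of the distribution functions at points of continuity of the limit \cite[\S XIII.1]{feller}.
As $\mathcal N$ is monotone, we conclude that $K^p\mathcal N(\lambda)/\cX\to A\lambda^{-p/2}$ for each $\lambda>0$.
The left side of \eqref{q:main} is $\mathcal N(1)-\mathcal N(4)$.
\end{proof}

\section{Local Balance}\label{s:local}

In this section we state the flux relation on which both lemmas rest, and deduce them from it.

Given $v$, put $\Lambda=v^{-1/\alpha}\in2^{\Zahl}$, and measure lengths in units of $1/\Lambda$ and times in units of $\Lambda^{\alpha-1}$.
Then $v$ becomes $1$, the box has side $2\pi\Lambda$, and $t_1,t_2,t_*$ are multiplied by $\Lambda^{1-\alpha}$.
The pieces $u_\ell$, now with $\ell\le\Lambda$, still have covariance \eqref{q:Cl}, except that we absorb $u_*$ into $u_\Lambda$.
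The values of $\tht$ are unchanged, and $g_1:=\sup|\gb g|\lesssim\Lambda^{\alpha-2}$.
We use these units until further notice, and write $h=h_1$.

We fix $\eta\in(0,p/4)$ and consider small $r$ satisfying
\begin{equation}\label{q:adm}
  r^\eta\le\Lambda\le r^{-1/\eta}.
\end{equation}
Constants may depend on $\eta$ but not on $\Lambda$.
A quantity is \emph{negligible} if it is $O(r^N)$ for every $N$.
We put $T=r^p$, let $L\in[T,2T)$ be dyadic, and write $V_m=u_{>m}$ for the sum of the pieces with $\ell>m$.

Fix an integer $J$, large in terms of $\alpha$.
Let $Z\ge1$ be the least number such that, for all $x$ and $0\le t\le t_*$,
\begin{align*}
  &|\dy_t^i\gb^ju_\ell|\le Z\ell^{\alpha-(1-\alpha)i-j} &&(r^3\le\ell\le\Lambda,\ i+j\le J),\\
  &|\psi_\ell|\le Z\ell^{1+\alpha} &&(r^3\le\ell\le r),\\
  &|u_{<r^3}|\le Zr^{3\alpha}.
\end{align*}
On a cell of side $\ell$ and duration $\ell^{1-\alpha}$, each rescaled piece has Gaussian tails uniformly in $\ell$, by Fernique's theorem.
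A union bound shows that $Z>z$ has probability at most $Cr^{-C}\ex^{-cz^2}$.
We call $\{Z\le\log(1/r)\}$ the \emph{good event}.
Its complement makes a negligible contribution to the mean of anything bounded by $(Z/r)^C$.
This applies to all the averages below, because the space--time means of $W$ and $\chi$ are at most $r^{-C}$, and we shall discard that contribution without comment.

We write $\lpp$ for an inequality up to a factor $C(\log1/r)^C$, which holds on the good event if the two sides are random.
Summing over pieces, for $r^3\le m\le1$ and space--time derivatives $\dy^j$ of order $1\le j\le J$,
\begin{equation}\label{q:Vm}
  |u-V_m|\lpp m^\alpha,\qquad|\dy^jV_m|\lpp m^{\alpha-j}.
\end{equation}
In particular $u$ varies by $\lpp m^\alpha$ over space--time distances $Cm$.

We call $f(t,V)$ a \emph{weight} if its $j$th derivatives in $(t/t_*,V)$ are $\lesssim h(1+|\log h|)^{2j}$ for all $j\ge0$.
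Both $h$ and any smooth function with compact support in $\{h>0\}$ are weights.
Let $\hat h$ stand for $h(t,u(t,x))$ plus a negligible constant.
The derivatives of a weight are $\lpp\hat h$, and \eqref{q:Vm} gives the following stability property.
\begin{equation}\label{q:stab}
  \parbox{0.84\linewidth}{If $(t,x)$ is moved by at most $CL$, or $u$ is replaced by $V_m$ with $r^3\le m\le L$, then a weight changes by $\lpp r^c\hat h$ and, where $|u|\gtrsim1$, the direction $e$ changes by $\lpp r^c$.}
\end{equation}
Finally, for an arbitrary fixed $N$, let
\[
  S(r)=\sup_{|y|\le r}\av{hW(y)},\qquad\cE=\av{h\chi}+S(r)/T+g_1^2r^2+r^N .
\]
By the triangle inequality and \eqref{q:stab}, $S(Cr)\lesssim S(r)$ up to a negligible term.

The eddy diffusivity at unit speed in the direction $e$ is
\begin{equation}\label{q:D}
  \cD(y)=2\pi\int_{e^\perp}(1-\cos k\cdot y)\,P_k\,|k|^{-d-2\alpha}\dd k,\qquad\cL=\cD(y):\gb_y^2 .
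\end{equation}
We show in the Appendix that $|\cD|\lesssim|y_\perp|^\xi$ and that, on functions of $\rho=|y_\perp|$ and $y_\parallel$,
\begin{equation}\label{q:Lax}
  \cL=\rho^\xi\Bigl[c_1\Bigl(\dy_\rho^2+\frac{n-1+\xi}\rho\,\dy_\rho\Bigr)+c_0\,\dy_\parallel^2\Bigr],\qquad c_0>0 .
\end{equation}

\begin{theorem}\label{t:flux}
There is $\delta>0$ with the following property.
Let $f$ be a weight, and let $F(e,y)$ be smooth with compact support away from the axis $y_\perp=0$.
If $r$ is small, \eqref{q:adm} holds and $\kappa\le r^\xi$, then
\[
  \Bigl|\frac1T\Av{f\int W(ry)\,\cL F\dd y}-2\Av{f|u|\chi\int F\dd y}\Bigr|
  \le C\bigl(r^\delta+(\kappa r^{-\xi})^{1/2}\bigr)\cE ,
\]
where $C$ depends on $f$, $F$ and $N$.
\end{theorem}

The proof is given in \S\ref{s:sweep}.
To apply the theorem, we need to compare $S$ with averages over sets that depend on $e$.

\begin{lemma}\label{t:avg}
Let $q(e,y)\ge0$ be Lipschitz and compactly supported, and put $M_q(r)=\av{h\int W(ry)q\dd y}$.
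The following hold up to negligible terms.
\begin{itemize}
\item[(i)] If $q$ vanishes for $|y|\ge R$, then $M_q(r)\le C\bigl(\sup_e\int q\dd y+o(1)\bigr)S(Rr)$ as $r\to0$, with $C$ independent of $q$ and $R$.
\item[(ii)] If there is $c>0$ such that, for each $e$, $q\ge c$ on some ball of radius $3c$, then $S(r)\lesssim M_q(r)$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppressing $t$, we have
\begin{equation}\label{q:tri}
  W(x,y)\le2W(x,y')+2W(x+y,y'-y).
\end{equation}
Let $\overline W(x)$ be the mean of $W(x,\cdot)$ over the ball of radius $2Rr$.
Averaging \eqref{q:tri} over $|y'|\le Rr$ gives $W(x,y)\lesssim\overline W(x)+\overline W(x+y)$ for $|y|\le Rr$.
In the second term we take $x+y$ as the new variable.
By \eqref{q:stab}, this at most doubles $h$ and changes $q$ by $o(1)$.
As $\av{h\overline W}\lesssim S(Rr)$, we obtain (i).

For (ii), let $|y|\le cr$ and average \eqref{q:tri} over those $y'$ for which $y'/r$ lies in the concentric ball of radius $c$.
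Then $q(e(x),y'/r)\ge c$ and, by \eqref{q:stab}, $q(e(x+y),(y'-y)/r)\ge c/2$.
Hence $S(cr)\lesssim M_q(r)$, and $S(r)\lesssim S(cr)$.
\end{proof}

Two facts about $\cL$ will be used twice.
First, put $|y|_*^2=\rho^2/c_1+y_\parallel^2/c_0$.
By \eqref{q:Lax}, a function $F$ of $s=|y|_*$ satisfies $\cL F=\rho^\xi s^{1-d-\xi}(s^{d+\xi-1}F')'$.
Integrating twice shows that
\begin{equation}\label{q:solve}
  \cL F=\rho^\xi q_0(|y|_*)\quad\text{has a solution }F\in C_c^\infty(\Real^d)\text{ depending only on }|y|_*
\end{equation}
whenever $q_0\in C_c^\infty(0,\infty)$ and $\int q_0s^{d+\xi-1}\dd s=0$.

Second, let $F_\eps$ be the product of $F\in C_c^\infty$ with a smooth function of $\rho/\eps$ that vanishes for $\rho\le\eps$ and equals $1$ for $\rho\ge2\eps$.
Then $\cL(F-F_\eps)$ is $O(\eps^{\xi-2})$ and is supported in a bounded part of $\{\rho\le2\eps\}$.
Thus
\begin{equation}\label{q:cut}
  |\cL(F-F_\eps)|\le q_\eps,\qquad\int q_\eps\dd y\lesssim\eps^{n+\xi-2}\to0,
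\end{equation}
for some Lipschitz $q_\eps$ supported in a fixed ball.

\begin{proof}[Proof of Lemma~\ref{t:upper}]
Fix a non-zero $q_0\ge0$ in $C_c^\infty(1,2)$, and let $M(r)=M_q(r)$ with $q=\rho^\xi q_0(|y|_*)$.
By Lemma~\ref{t:avg}, $M$ and $S$ are comparable up to negligible terms.
Let $F$ be given by \eqref{q:solve} for the profile $2^{-d-\xi}q_0(s/2)-q_0(s)$.
Then
\[
  M(2r)-M(r)=\Av{h\int W(ry)\,\cL F\dd y}.
\]
We apply Theorem~\ref{t:flux} to $F_\eps$ with $f=h$, and Lemma~\ref{t:avg}(i) to $q_\eps$.
For $\kappa\le r^\xi$ this gives
\[
  M(2r)-M(r)\le\bigl[C\eps^{n+\xi-2}+o(1)+C_\eps(\kappa r^{-\xi})^{1/2}\bigr]M(r)
  +C_\eps\bigl[r^p(\av{h\chi}+g_1^2r^2)+r^N\bigr],
\]
where $o(1)$ refers to $r\to0$ with $\eps$ fixed.
Choose $\eps$ small and then $B$ large.
For small $r$ with $B\kappa\le r^\xi$ we obtain
\begin{equation}\label{q:rec}
  M(2r)\le2^{p/2}M(r)+C\bigl[r^p(\av{h\chi}+g_1^2r^2)+r^N\bigr].
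\end{equation}

If instead $B\kappa>(r/2)^\xi$, we use $W(y)\le|y|^2\int_0^1|\gb\tht(x+sy)|^2\dd s$ and \eqref{q:stab} to get
\[
  M(r)\lesssim r^2\kappa^{-1}(\av{h\chi}+r^N)+r^N\lesssim r^p\av{h\chi}+r^N .
\]
Condition \eqref{q:adm} persists when $r$ is decreased.
So we can halve $r$ repeatedly, using \eqref{q:rec}, until this last case is reached.
Since $2^{p/2}<2^p$, the resulting series is geometric, and for all $\kappa$
\begin{equation}\label{q:Sloc}
  S(r)\lesssim r^p(\av{h\chi}+g_1^2r^2)+r^N .
\end{equation}

It remains to restore the original units.
A length $r$ in those units is $r\Lambda\le r^{1-\beta/\alpha}$ in the present ones.
For $r^\beta\le v\le\log(1/r)$, it satisfies \eqref{q:adm} with $\eta$ depending only on $\alpha$ and $\beta$.
The three terms in \eqref{q:Sloc} become $vr^p\av{h_v\chi}$, at most $Cv^{1/\alpha}r^{2+p}$, and an arbitrarily high power of $r$.
\end{proof}

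\begin{proof}[Proof of Lemma~\ref{t:limit}]
Here $\Lambda$ is fixed, and the statement is invariant under the change of units.
Let $(t_1,t_2)$ contain the support of $\vtt$, and take $f=\vtt\zeta_1$.
The map $q\mapsto r^{-p}\av{f\int W(ry)q\dd y}$ defines a positive axisymmetric measure on $\Real^d$.
By Lemma~\ref{t:avg}(i) and \eqref{q:Sloc}, any sequence as in the lemma has a subsequence along which these measures converge vaguely to an axisymmetric density $U$ with $0\le U\lesssim|y|^p$.
We may assume that $\av{f\chi|u|}$ converges too, say to $X$.
It suffices to show that $U=aX\rho^p$.

By \eqref{q:Sloc} $\cE$ is bounded, so Theorem~\ref{t:flux} gives $\int U\cL F=2X\int F$ for axisymmetric $F$ supported away from the axis.
The operator \eqref{q:Lax} is symmetric with respect to Lebesgue measure on $\Real^d$, and $\cL\rho^p=npc_1$.
So $aX\rho^p$ satisfies the same identity.
Using \eqref{q:cut}, we see that $U_1=U-aX\rho^p$ satisfies $\int U_1\cL F=0$ for all axisymmetric $F\in C_c^\infty(\Real^d)$.

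Now $\cL$ commutes with translations along the axis.
By \eqref{q:solve}, there is therefore for each $z\in\Real$ a number $\mu(z)$ such that
\[
  \int U_1\,\rho^\xi q_0(|y-ze|_*)\dd y=\mu(z)\int\rho^\xi q_0(|y|_*)\dd y
  \qquad\text{for all }q_0\in C_c^\infty(0,\infty).
\]
Replace $q_0(s)$ by $q_0(s/R)$ and recall that $|U_1|\lesssim|y|^p$.
Letting $R\to0$ gives $\mu(0)=0$.
For large $R$ we get $|\mu(z)-\mu(0)|\lesssim|z|R^{p-1}$, which tends to $0$.
Thus $\mu\equiv0$.
By approximation we may now take $q_0=\ex^{-\lambda s^2}$, and we find
\[
  \int U_1\,\rho^\xi\,\ex^{-\lambda|y|_*^2+\nu y_\parallel}\dd y=0\qquad\text{for all }\lambda>0,\ \nu\in\Real .
\]
The pair $(|y|_*^2,y_\parallel)$ determines $(\rho,y_\parallel)$, so $U_1=0$ by uniqueness of Laplace transforms.
\end{proof}

\section{Sweeping Expansion}\label{s:sweep}

We now prove Theorem~\ref{t:flux}, keeping the units and conventions of \S\ref{s:local} and assuming $\kappa\le r^\xi$.
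A prime on $\tht$ or $\chi$ denotes evaluation at $x+y$.
We write $\delta u=u(t,x+y)-u(t,x)$, and likewise $\delta\tht$, $\delta g$, and so on.
Put
\[
  \cA=\dy_t+u(t,x)\cdot\gb_x+\delta u\cdot\gb_y,\qquad\pr\Psi=\Av{r^{-d}\int W\,\Psi\dd y}.
\]
By a \emph{test function} we mean a smooth random $\Psi(t,x,y)$, compactly supported in $0<t<t_*$, with the following properties.
It vanishes for $|y|\ge Cr$, and it is bounded by $(Z/r)^C$ together with the derivatives that we use.
On the good event it vanishes unless $1/C\le|u(t,x)|\le C$ and $|y_\perp|\ge r/C$.

By \eqref{q:tht}, $\cA W=2\,\delta\tht\,(\kappa\Delta\tht'-\kappa\Delta\tht+\delta g)$.
Integration by parts gives
\begin{equation}\label{q:energy}\begin{aligned}
  \pr{\cA\Psi}=\Bigl\langle r^{-d}\!\int\Bigl\{&(\chi+\chi')\Psi-2\,\delta\tht\,\delta g\,\Psi\\
  &+2\kappa\,\delta\tht\,\bigl[\gb\tht'\cdot\gb_y\Psi-\gb\tht\cdot(\gb_x-\gb_y)\Psi\bigr]\Bigr\}\dd y\Bigr\rangle .
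\end{aligned}\end{equation}
By Cauchy--Schwarz and \eqref{q:stab}, for $|y|\le Cr$,
\begin{equation}\label{q:CS}
  \av{\hat h\,|\delta\tht\,\delta g|}\lesssim T^{1/2}\cE,\qquad
  \av{\hat h\,|\delta\tht|\,(|\gb\tht|+|\gb\tht'|)}\lesssim(T/\kappa)^{1/2}\cE .
\end{equation}
Since $\kappa T\le r^2$, we have two basic estimates, in which $\gb=(\gb_x,\gb_y)$:
\begin{align}
  &|\Psi|\lpp\lambda\hat h &&\Longrightarrow\quad|\pr\Psi|\lpp\lambda T\cE,\label{q:b1}\\
  &|\Psi|+r|\gb\Psi|\lpp\lambda\hat h &&\Longrightarrow\quad|\pr{\cA\Psi}|\lpp\lambda\cE.\label{q:b2}
\end{align}

Next we define the first iterate about uniform motion.
Given a test function $G$ and a dyadic $m\in[r^3,L]$, let $V=V_m(t,x)$ and $\tau=C_0m$, with $C_0$ a large constant.
Put
\[
  G_s(t,x,y)=G(t+s,x+sV,y),\qquad H=\int_0^\tau G_s\dd s .
\]
By \eqref{q:Vm}, $|V_L(t+s,x+sV)-V_L(t,x)|\lpp L^\alpha(1+|V|)$.
So on the good event $|V|$ is comparable to $1$ wherever $G_s\ne0$.
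It follows from \eqref{q:stab} that $G_s$ and $H$ are test functions, and that $\hat h$ at the shifted point can be replaced by $\hat h$.
The chain rule gives $\cA H=G_\tau-G+Q$, where
\begin{equation}\label{q:Q}
  Q=\int_0^\tau\bigl[u-V+s(\dy_t+u\cdot\gb)V\bigr]\cdot(\gb_xG)_s\dd s+\delta u\cdot\gb_yH .
\end{equation}
On the support of the integrand the square bracket is $\lpp m^\alpha$, and $|\delta u|\lpp r^\alpha$.
Our basic identity is
\begin{equation}\label{q:step}
  \pr G=\pr{G_\tau}+\pr Q-\pr{\cA H}.
\end{equation}
In $G_\tau$ the velocity is evaluated downstream, where it has not yet acted on the tracer.
The next lemma makes this precise.
We fix a small $\gamma>0$ and dyadic numbers $\ell_\pm$ within a factor $2$ of $r^{1\mp\gamma}$.

\begin{lemma}\label{t:indep}
Let $\max\{r^3,\kappa r^{-\alpha/2}\}\le m\le L$ and $V=V_m(t,x)$.
Let $w$ be a sum of pieces with $\ell\le m$, and let $\cG$ be the $\sigma$-field generated by all the other pieces.
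Let $\Theta$ be a polynomial in values of $w$ and its derivatives at $\cG$-measurable points $(\bar t,\bar x)$ with $\bar t\ge t$, whose coefficients are $\cG$-measurable test functions; integrals of such polynomials over a parameter are also allowed.
Suppose that, on the good event and wherever a coefficient is non-zero, these points satisfy $|\bar x-x|\lesssim L$ and either
\begin{itemize}
\item[(a)] $(\bar x-x)\cdot V/|V|\ge|y|+3m$, or
\item[(b)] $m\le\ell_-$ and $\bar x=x+\tau V$ with $\tau|V|\ge3m$.
\end{itemize}
Then $\pr\Theta-\pr{\EV(\Theta\,|\,\cG)}$ is negligible.
\end{lemma}

\begin{proof}
Fix $(t,x,y)$.
Let $\Omega_0\in\cG$ be the event that the points are placed as stated, that $1/C\le|V|\le C$, and that the component of $y$ normal to $V$ has length at least $r/C$.
For a suitable $C$, the coefficients vanish on the part of the good event outside $\Omega_0$.
We may therefore work on $\Omega_0$.

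Let $\sigma=2m^{1-\alpha}$.
By \eqref{q:adm}, $\sigma$ is much smaller than both $t$ and $\Lambda$, so what follows takes place at positive times and does not wrap around the box.
For $z\in\{x,x+y\}$ we have
\[
  \tht(t,z)=\EV_B\Bigl[\tht(t-\sigma,X_\sigma)+\int_0^\sigma g(X_s)\dd s\Bigr],\qquad
  \mathrm dX_s=-u(t-s,X_s)\dd s+\sqrt{2\kappa}\dd B_s,
\]
with $X_0=z$, where $\EV_B$ averages over the Brownian motion only.
With $\eps_0=1/\log(1/r)$, define the upstream cone
\[
  \mathcal U_z=\{(t-s,z'):0\le s\le\sigma,\ |z'-z+sV|\le\eps_0(s+m)\}.
\]
Let $\tilde\tht(z)$ be the same expectation restricted to the paths that stay in $\mathcal U_z$.
By Girsanov's formula, $\tilde\tht(z)$ is determined by $V$, by $u$ in $\mathcal U_z$, and by $u$ up to time $t-\sigma$.

On the good event, $|u-V|\lpp(\sigma+r)^\alpha$ in $\mathcal U_z$, and this is at most $\eps_0/2$.
A path can then leave the cone only if $\sqrt{2\kappa}|B_s|\ge\eps_0(s+m)/2$ for some $s$.
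This has probability at most $2d\exp(-c\eps_0^2m/\kappa)$, which is negligible.
So we may replace $W$ by $\widetilde W=|\tilde\tht(x+y)-\tilde\tht(x)|^2$.

We claim that each $\bar x$ is at distance at least $2m$ from the spatial projections of both cones.
Measured from $x$ along $V$, the points of $\mathcal U_x$ advance by at most $m$ and those of $\mathcal U_{x+y}$ by at most $|y|+m$.
This settles case (a), and also $\mathcal U_x$ in case (b).
In case (b), the points of $\mathcal U_{x+y}$ with $s\ge C'r$ lie behind $x$ if $C'$ is large.
Those with $s\le C'r$ are at distance at least $r/C-o(r)\ge2m$ from the line $x+\Real V$.
This proves the claim.

The covariance of $w$ vanishes for spatial separations exceeding $m$ and for time lags exceeding $m^{1-\alpha}$.
As $w$ is Gaussian, $\widetilde W$ and $\Theta$ are therefore conditionally independent given $\cG$.
We may thus replace $\Theta$ by $\EV(\Theta\,|\,\cG)$, and then replace $\widetilde W$ by $W$ again.
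\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:flux}]
For dyadic $m\in[\ell_+,L]$, let $\cC_m$ be the class of test functions that are determined by the pieces with $\ell>m$ and satisfy
\[
  |\gb_x^i\gb_y^j\Psi|\lpp m^{-i}r^{-j}\hat h .
\]
These bounds are needed only up to an order depending on $\alpha$, which fixes $J$.
Note that $\cC_m\subset\cC_{\ell_+}$.
We estimate the flux $\pr{\delta u_\ell\cdot\gb_y\Psi}$ in three ranges of $\ell$.
In exponents, $C$ is independent of $\gamma$.

\smallskip
\emph{Small scales.}
We claim that, for $\Psi\in\cC_{\ell_+}$,
\begin{equation}\label{q:small}
  |\pr{\delta u_{<\ell_-}\cdot\gb_y\Psi}|\lpp r^{2\alpha\gamma}\cE .
\end{equation}
The substitution $(x,y)\mapsto(x+y,-y)$ preserves $W$.
It is therefore enough to consider $G=u_\ell(t,x)\cdot\Xi$, where $\Xi$ is a vector of test functions, determined by $u_{>\ell_+}$'s pieces, with $|\Xi|+r|\gb\Xi|\lpp\hat h/r$.

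By \eqref{q:b1}, the pieces with $\ell<r^3$ together contribute $\lpp r^{3\alpha-1}T\cE=r^\alpha\cE$.

If $r^3\le\ell<\kappa r^{-\alpha/2}$, we write $u_\ell=\operatorname{div}\psi_\ell$ and integrate by parts in $x$.
Using \eqref{q:CS} and then $\kappa\le r^\xi$,
\[
  |\pr G|\lpp\ell^{1+\alpha}\bigl[r^{-1}(T/\kappa)^{1/2}+r^{-2}T\bigr]\cE
  \lesssim\kappa^{1/2+\alpha}r^{-\xi/2-\alpha(1+\alpha)/2}\cE\le r^{\alpha/2}\cE .
\]

For the remaining $\ell<\ell_-$ we use \eqref{q:step} with $m=\ell$.
The term $\pr{G_\tau}$ is negligible by Lemma~\ref{t:indep}(b), since $G_\tau$ is linear in $u_\ell$.
We have
\[
  |H|+r|\gb H|\lpp\ell^\alpha\hat h,\qquad|Q|\lpp(\ell^{2\alpha}r^{-1}+\ell^{1+\alpha}r^{\alpha-2})\hat h .
\]
So \eqref{q:b1}--\eqref{q:b2} give $|\pr G|\lpp[\ell^\alpha+(\ell/r)^{2\alpha}]\cE$.
There are $O(\log1/r)$ values of $\ell$, and summing proves \eqref{q:small}.

\smallskip
\emph{Scales near $r$.}
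Let $w=\sum_{\ell_-\le\ell\le\ell_+}u_\ell$, $\Psi\in\cC_{\ell_+}$ and $G=\delta w\cdot\gb_y\Psi$.
We use \eqref{q:step} with $m=\ell_+$.
For $j\le2$ we have $|\gb^jG|\lpp r^{\alpha-1-j-C\gamma}\hat h$ and $|\gb^jH|\lpp r^{\alpha-j-C\gamma}\hat h$.
The term $\pr{G_\tau}$ is negligible by Lemma~\ref{t:indep}(a).
Hence
\begin{equation}\label{q:band}
  |\pr{\delta w\cdot\gb_y\Psi}-\pr Q|\lpp r^{\alpha-C\gamma}\cE,\qquad|Q|\lpp r^{2\alpha-1-C\gamma}\hat h .
\end{equation}
In particular, \eqref{q:b1} gives $|\pr{\delta w\cdot\gb_y\Psi}|\lpp r^{-C\gamma}\cE$.

\smallskip
\emph{Large scales.}
Let $\ell_+<\ell\le L$, $\Psi\in\cC_\ell$ and $G=\delta u_\ell\cdot\gb_y\Psi$.
We use \eqref{q:step} with $m=\ell$.
Now $|\gb_x^i\gb_y^jG|\lpp\ell^{\alpha-1-i}r^{-j}\hat h$, so by \eqref{q:Vm} $\ell^{-\alpha}H\in\cC_{\ell/2}$, with one derivative fewer.
Again $\pr{G_\tau}$ is negligible by Lemma~\ref{t:indep}(a).
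Both the integral in \eqref{q:Q} and $\delta u_{\ge\ell}\cdot\gb_yH$ are $\lpp\ell^{2\alpha-1}\hat h$.
Therefore
\begin{equation}\label{q:large}
  |\pr{\delta u_\ell\cdot\gb_y\Psi}|\lpp\bigl[\ell^\alpha+(r/\ell)^p\bigr]\cE+|\pr{\delta u_{\le\ell/2}\cdot\gb_yH}| .
\end{equation}

The last term is a flux of the same kind, but its test function is smaller by $\ell^\alpha\le L^\alpha$.
We can thus iterate.
We claim that, for each fixed $j\ge0$, all $m\in[\ell_+,L]$ and all $\Psi\in\cC_m$,
\[
  |\pr{\delta u_{\le m}\cdot\gb_y\Psi}|\lpp(r^{-C\gamma}+r^{-\alpha}L^{j\alpha})\cE .
\]
For $j=0$ this is \eqref{q:b1}.
To pass from $j$ to $j+1$, add \eqref{q:small}, the bound following \eqref{q:band}, and \eqref{q:large} for $\ell_+<\ell\le m$, applying the claim for $j$ to $\ell^{-\alpha}H$.
The constant in $r^{-C\gamma}$ does not change in this step.
Taking $j\ge1/p$ leaves the bound $r^{-C\gamma}\cE$.
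Inserting it in \eqref{q:large} and summing, we find for $\Psi\in\cC_L$
\begin{equation}\label{q:large2}
  \sum_{\ell_+<\ell\le L}|\pr{\delta u_\ell\cdot\gb_y\Psi}|\lpp\bigl(L^\alpha r^{-C\gamma}+r^{\gamma p}\bigr)\cE .
\end{equation}

\smallskip
\emph{The main term.}
From now on we take
\[
  \Psi=f(t,V_L)\,|V_L|\,F(V_L/|V_L|,\,y/r)\in\cC_L ,
\]
and we evaluate $\pr Q$ in \eqref{q:band}.
Thus $m=\ell_+$ and $V=V_{\ell_+}$, and $\cG$ is generated by the pieces not in $w$.

Let $Q^\flat$ be obtained from \eqref{q:Q} by replacing $u$, where it appears explicitly, with the sum of the pieces with $\ell\ge r^{1+\sqrt\gamma}$.
Then
\[
  |Q-Q^\flat|\lpp r^{2\alpha-1+\alpha\sqrt\gamma-C\gamma}\hat h,\qquad
  |Q^\flat|+r|\gb Q^\flat|\lpp r^{2\alpha-1-C\sqrt\gamma}\hat h .
\]
We apply \eqref{q:step} a second time, with $Q^\flat$ in place of $G$ and the same $m$.
The new iterate satisfies the hypothesis of \eqref{q:b2} with $\lambda=r^{2\alpha-C\sqrt\gamma}$, and the new remainder is $\lpp r^{3\alpha-1-C\sqrt\gamma}\hat h$.

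The shifted function $Q^\flat_\tau$ is a quadratic polynomial in $w$, evaluated at the points $x+\tau V+sV'$ and $x+y+\tau V+sV'$ with $0\le s\le\tau$.
Here $V'$ is the value of $V_{\ell_+}$ at the shifted point, so $V'=V+o(1)$ on the good event.
Lemma~\ref{t:indep}(a) therefore applies.
With $\overline Q=\EV(Q^\flat\,|\,\cG)$, we obtain
\begin{equation}\label{q:Qbar}
  |\pr Q-\pr{\overline Q_\tau}|\lpp\bigl(r^{\alpha\sqrt\gamma-C\gamma}+r^{\alpha-C\sqrt\gamma}\bigr)\cE .
\end{equation}

Since $G$ and $H$ are linear in $w$, the only terms of $Q^\flat$ that are not linear in $w$ are
\[
  w\cdot\gb_xH+\delta w\cdot\gb_yH=\operatorname{div}_x(wH)+\operatorname{div}_y(\delta w\,H).
\]
Let $C_w=\sum_{\ell_-\le\ell\le\ell_+}C_\ell$ be the covariance of $w$.
Using that it is divergence-free,
\begin{align*}
  \overline Q={}&\operatorname{div}_x\int_0^\tau\bigl[C_w(s,sV+y)-C_w(s,sV)\bigr](\gb_y\Psi)_s\dd s\\
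  &+\int_0^\tau\bigl[2C_w(s,sV)-C_w(s,sV+y)-C_w(s,sV-y)\bigr]:(\gb_y^2\Psi)_s\dd s .
\end{align*}
In the first line the derivative falls on $V$ or on $\Psi$.
As $|\gb V|\lpp r^{\alpha-1}$ and $|\gb_x\gb_y\Psi|\lpp\hat h/(rL)$, that line is $\lpp r^{3\alpha-1-C\gamma}\hat h$.

In the second line we make two replacements, each with an error of at most that size.
First, $C_w(s,\cdot)$ becomes $C_w(0,\cdot)$, because $|\dy_tC_w|\lesssim r^{3\alpha-1-C\gamma}$.
Second, $(\gb_y^2\Psi)_s$ becomes $\gb_y^2\Psi$, because $\Psi$ varies in $(t,x)$ on the scale $L$ and $\tau/L\lesssim r^{2\alpha-\gamma}$.
The bracket then vanishes for $s\ge\tau$.
Since $C_w$ is even, its integral is
\[
  \int_{\Real}\bigl[C_w(0,sV)-C_w(0,sV+y)\bigr]\dd s=\frac1{|V|}\sum_{\ell_-\le\ell\le\ell_+}\cD_\ell(y),
\]
in the notation \eqref{q:Dl} of the Appendix, with axis $V/|V|$.
By the bound there, this differs from $\cD(y)/|V|$ by $O(r^{\xi+\gamma p})$.

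Off the axis, $\cD$ is smooth in $(e,y)$.
By \eqref{q:stab}, we may thus undo the shift by $\tau$ and replace $V$ and $V_L$ by $u(t,x)$, with a relative error $\lpp r^c$.
Recalling that $\cD$ is homogeneous of degree $\xi$ and that $r^{\xi-2}=1/T$, we arrive at
\begin{equation}\label{q:mainterm}
  \Bigl|\pr{\overline Q_\tau}-\frac1T\Av{f\int W(ry)\,\cL F\dd y}\Bigr|\lpp\bigl(r^{\alpha-C\gamma}+r^{\gamma p}+r^c\bigr)\cE .
\end{equation}

\smallskip
\emph{Conclusion.}
We fix $\gamma$ so small that all the powers of $r$ multiplying $\cE$ in \eqref{q:small}, \eqref{q:band} and \eqref{q:large2}--\eqref{q:mainterm} are positive.
By \eqref{q:Vm}, both $(\dy_t+u\cdot\gb_x)\Psi$ and $\delta u_{>L}\cdot\gb_y\Psi$ are $\lpp L^{\alpha-1}\hat h$, so they contribute $\lpp L^\alpha\cE$ to $\pr{\cA\Psi}$.
Adding all the ranges and absorbing the logarithms, we have for some $\delta>0$
\[
  \pr{\cA\Psi}=\frac1T\Av{f\int W(ry)\,\cL F\dd y}+O(r^\delta\cE).
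\]

On the other hand, $|\Psi|+r|\gb\Psi|\lesssim\hat h$ on the good event, with no logarithmic factor, since $|\gb_x\Psi|\lpp L^{\alpha-1}\hat h$.
So \eqref{q:energy}, \eqref{q:CS} and \eqref{q:stab} give
\[
  \pr{\cA\Psi}=2\Av{f|u|\chi\int F\dd y}+O\bigl((r^\delta+(\kappa r^{-\xi})^{1/2})\cE\bigr).
\]
Comparing the two expressions proves the theorem.
\end{proof}

\section*{Appendix: The Eddy Diffusivity}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

Define $C_\ell$ by \eqref{q:Cl} for all $\ell\in2^\Zahl$.
For a unit vector $e$, let
\begin{equation}\label{q:Dl}
  \cD_\ell(y)=\int_\Real\bigl[C_\ell(0,se)-C_\ell(0,se+y)\bigr]\dd s .
\end{equation}
This is even in $y$ and vanishes at $y=0$, so by scaling
\[
  |\cD_\ell(y)|\lesssim\ell^\xi\min\{1,|y|^2/\ell^2\}.
\]
For $|y|\lesssim r$, the terms with $\ell\notin[\ell_-,\ell_+]$ therefore sum to $O(\ell_-^\xi+r^2\ell_+^{\xi-2})=O(r^{\xi+\gamma p})$.

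We have $C_\ell(0,x)=\int_{\Real^d}m_\ell(|k|)P_k\ex^{\im k\cdot x}\dd k$, where $m_\ell\ge0$ and $\sum_\ell m_\ell=|k|^{-d-2\alpha}$ by \eqref{q:Phi}.
Integration along $e$ restricts $k$ to $e^\perp$ and gives a factor $2\pi$.
Hence $\sum_\ell\cD_\ell$ is the tensor $\cD$ in \eqref{q:D}.

This tensor depends only on $y_\perp$, is homogeneous of degree $\xi$, and is equivariant under the orthogonal maps of $e^\perp$.
Since $P_ke=e$ for $k\in e^\perp$, it has the form
\[
  \cD=\rho^\xi\bigl[c_0\,e\otimes e+c_1\,\omega\otimes\omega+c_2\,(I-e\otimes e-\omega\otimes\omega)\bigr],\qquad\omega=y_\perp/\rho .
\]
Here $c_0=2\pi\int_{\Real^n}(1-\cos k_1)|k|^{-n-\xi}\dd k$, and $c_1$ is as in Theorem~\ref{t:main}.
Both are finite because $0<\xi<2$.
The constant $c_1$ is positive exactly when $n\ge2$, which is why we need $d\ge3$.
Finally, $P_kk=0$ makes $\cD$ divergence-free, which means that $(n-1)c_2=(n-1+\xi)c_1$.
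This gives \eqref{q:Lax}.

\bigskip\hbox to\hsize{\qquad\hrulefill\qquad}\medskip

\end{document}
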